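\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\bH}{\mathbf H}\newcommand{\bG}{\mathbf G}\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

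\begin{document}
\title{Poisson Limit Theorems in the Geometry of Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of points of a fixed lattice in a thin spherical shell with a random centre. For $\Z^d$, and for every rational lattice of dimension $d\ge4$, we prove that this number has a Poisson limit when the volume of the shell is fixed and its radius tends to infinity outside a set of density zero. We also prove the Berry--Tabor conjecture, in probability, for the standard torus $\R^d/\Z^d$ with a random Aharonov--Bohm flux. This includes the exponential law for the gaps between eigenvalues. Both results come from a rigidity theorem for point processes, whose only arithmetic inputs are a second moment and a spectral gap.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Lambda$ be a lattice of covolume one in $\R^d$. If the lattice or the position of a domain is chosen at random, the number of lattice points in the domain is a random variable, and one would like to know its law. Bj\"orklund and Gorodnik \cite{BG} start from the heuristic that the counts in distant pieces of unit volume are nearly independent. They turn it into a Central Limit Theorem for domains tessellated by a diagonal group, where exponential mixing is available.

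The strongest form of this heuristic concerns a domain of \emph{bounded} volume, spread so thinly that all its parts are independent, even adjacent ones. The count should then be Poisson. The basic example is a thin shell around a large sphere with centre $\alpha$. Since the numbers $4\pi^2|m-\alpha|^2$, $m\in\Lambda$, form the spectrum of a flat torus with flux $\alpha$, this is an instance of the Berry--Tabor conjecture \cite{BT}.

Sinai \cite{Si} and Major \cite{Maj} proved the Poisson law for rough random curves that depend on infinitely many parameters. For a fixed lattice and a shifted sphere, the known results concern correlations of low order. Cheng, Lebowitz and Major \cite{CLM} found the Poisson variance for randomly shifted planar annuli; see \cite{CGG} for higher dimensions and \cite{Sch} for a recent discussion of the conjectured limit law. Marklof \cite{M1,M2} proved that the values $|m-\alpha|^2$, $m\in\Z^d$, have Poisson pair correlation under Diophantine conditions on $\alpha$. Related results on correlations for tori without flux are in \cite{Sa,V,EMM,ABR,KMW}.

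The aim of this paper is to obtain the full limit law when the lattice is fixed and only the $d$ coordinates of $\alpha$ are random. We compute no arithmetic moment beyond the second. Small changes of the centre and the radius become symmetries of any limiting process, and make it a stationary process of hyperplanes whose normals lie on a quadratic cone. Davidson asked whether stationarity and the absence of parallels force a line process to be a mixture of Poisson processes, and Kallenberg \cite{Ka} found a counterexample built from lattices. We show that the curvature of the cone, together with one ergodicity assumption, excludes all counterexamples.

The comparison of nearby orbits in Section \ref{s:scales} is modelled on Ratner's shearing argument \cite{Ra}. Our use of the Gleason--Yamabe theorem to find a hidden Lie group is in the spirit of \cite{Hr}. A different rigidity theorem, for invariant random subsets of $\Z^d$, is due to Fr\k{a}czyk and Machado \cite{FM}.

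\section{Main results}

\subsection{Lattice points in thin shells}
We fix $d\ge4$ and a lattice $\Lambda\subset\R^d$ of covolume one which is \emph{rational}, meaning that its Gram matrix is proportional to a rational matrix. Let $\alpha$ be uniformly distributed in $\R^d/\Lambda$. We write $\omega_d$ for the volume of the unit ball, and list the numbers $\omega_d|m-\alpha|^d$, $m\in\Lambda$, as
$$E_1(\alpha)\le E_2(\alpha)\le\cdots.$$
Their mean spacing is one. Let $X_E$ be the point process $\{E_n(\alpha)-E\}_{n\ge1}$, and let $\Pi$ be the Poisson process of intensity one on $\R$.

\begin{theorem}[Poisson law for lattice counting]\label{t:shell}
For every bounded, vaguely continuous function $f$ of a point configuration,
$$\frac1L\int_E^{E+L}\big|\E f(X_{E'})-\E f(\Pi)\big|\,dE'\longrightarrow0\qquad\text{as }\min(E,L)\to\infty.$$
In particular, as the radius tends to infinity outside a set of density zero, the number of points of $\Lambda$ in a shell of volume $\ell$ centred at $\alpha$ converges in law to a Poisson variable of mean $\ell$.
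\end{theorem}

\subsection{Spectral statistics}
The Berry--Tabor conjecture concerns the statistics of a single spectrum. We show that these are asymptotically deterministic.

\begin{theorem}[Berry--Tabor conjecture in probability]\label{t:bt}
For all $\ell>0$ and integers $k\ge0$,
\begin{align*}
\frac1T\big|\{E\in[0,T]:\ |X_E\cap[0,\ell]|=k\}\big|&\longrightarrow e^{-\ell}\frac{\ell^k}{k!},\\
\frac1T\,\#\{n\le T:\ E_{n+1}(\alpha)-E_n(\alpha)>\ell\}&\longrightarrow e^{-\ell}
\end{align*}
in probability as $T\to\infty$.
\end{theorem}

Passing to a subsequence, we obtain the following.

\begin{corollary}
For almost every $\alpha$, the gap distribution converges to the exponential law along a subsequence. In particular, the gaps $E_{n+1}(\alpha)-E_n(\alpha)$ are unbounded.
\end{corollary}

Our method gives no rate, so it does not give almost sure convergence along all $T$. It also leaves open the dimensions $d=2,3$ and irrational lattices.

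\subsection{A rigidity theorem}
Fix a prime $p$ and a finite set $I$ of labels. Put $D=(\Q_p/\Z_p)^2$ and
$$Y=S^{d-1}\times\Z_p^2\times I\times\R\times D,\qquad y=(\theta,u,i,t,s).$$
Let $\vol$ be the measure which on the label $i$ is $c_i>0$ times the product of the invariant measures. Let $V_0$ be the space of affine functions of $\theta$. Let $N$ be the group of maps
$$\nu(u)=au^\perp+b,\qquad a\in\Q_p,\quad b\in\Q_p^2,\quad u^\perp=(-u_2,u_1).$$
The abelian group $U=V_0\times N$ acts on $Y$ by
$$y+(v,\nu)=(\theta,u,i,\,t+v(\theta),\,s+\nu(u)).$$
Let $K_\infty$ be a compact connected Lie group acting transitively on $S^{d-1}$ by rotations. The group $K=K_\infty\times\Z_p^2$ acts on $Y$ by rotating $\theta$ and translating $u$. It normalises $U$.

\begin{theorem}[Rigidity]\label{t:rig}
Let $U\rtimes K$ act on a standard probability space $\Omega$, preserving the measure, and let $S$ be an equivariant point process on $Y$. Suppose that
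\begin{enumerate}
\item[(i)] $S$ has intensity $\vol$, and its second factorial moment measure is at most $\vol\otimes\vol$;
\item[(ii)] every $U$-invariant function on $\{(y,\omega):y\in S(\omega)\}$ agrees almost everywhere with a function of $(\theta,u,i)$.
\end{enumerate}
Then $S$ is a Poisson process.
\end{theorem}

We call the invariant functions in (ii) \emph{marks}. The proof is by contradiction. In Section \ref{s:factor} we show that a non-Poisson process gives rise to a process whose small self-joinings are all translations. In Section \ref{s:scales} we show that no such process exists.

\section{Ingredients in the proofs}

\subsection{The limiting processes}
We first deduce Theorems \ref{t:shell} and \ref{t:bt} from Theorem \ref{t:rig}. Let $Q$ be an integral quadratic form on $\Lambda$ proportional to $|\cdot|^2$. Choose $p\nmid2\det Q$ such that $Q$ has Witt index at least two over $\Q_p$. If $d\ge5$, any $p\nmid 2\det Q$ will do, and if $d=4$, we need $\det Q$ to be a square modulo $p$. Then $\Lambda\otimes\Z_p$ has coordinates $(s,u,y')\in\Z_p^2\times\Z_p^2\times\Z_p^{d-4}$ with $Q=s\cdot u+Q'(y')$. The maps $n(a):s\mapsto s+au^\perp$ form a root subgroup of $\mathrm{Spin}(Q)(\Q_p)$.

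Let $\bH$ be the almost $\Q$-simple factor of $\mathrm{Spin}(Q)$ containing this root subgroup. It is the whole spin group unless $d=4$ and $\det Q$ is a square. In all cases $K_\infty=\bH(\R)$ is transitive on the sphere. We use the following known estimate. For every compact open subgroup of $\bH(\Q_p)$ there is a function $\Xi$, vanishing at infinity, such that
\begin{equation}\label{e:gap}
|\langle n(a)f,f\rangle|\le\Xi(a)\|f\|_2^2
\end{equation}
for all $f\in L^2(\bH(\A)/\bH(\Q))$ of mean zero fixed by that subgroup. Strong approximation excludes invariant vectors. For $d\ge5$, \eqref{e:gap} is then the uniform decay of matrix coefficients in higher rank \cite{Oh}. For $d=4$ it follows from the Jacquet--Langlands correspondence and the bound of Gelbart and Jacquet \cite{JL,GJ}.

Let $\bG$ be the semidirect product of $\bH$ with the translations of $\Lambda_\Q$, and give $X=\bG(\A)/\bG(\Q)$ its invariant probability measure. For $g\in X$, keep those points $y\in g\Lambda_\Q$ which are integral at all primes other than $p$, and for which $u$ and $y'$ are integral. The points with $s$ integral form a translate of a lattice in $\R^d$. On an open subset $X_0\subset X$, invariant under real translations, this is a uniformly random translate of a rotated copy of $\Lambda$.

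Consider sequences of radii $R_i\to\infty$, $i\in I$, and of scales $\xi$, such that
\begin{equation}\label{e:radii}
d\omega_dR_i^{d-1}/\xi\to c_i,\qquad \xi|R_i-R_{i'}|\to\infty\quad(i\ne i').
\end{equation}
To each point $y$ that we kept and each label $i$ we assign the point
$$\big(y_\infty/|y_\infty|,\ u,\ i,\ \xi(|y_\infty|-R_i),\ s\bmod\Z_p^2\big)\in Y.$$
Let $\cM$ be the set of all limit laws of these point processes. It is compact and invariant under translation of $t$.

\begin{lemma}\label{l:lim}
Every $\lambda\in\cM$ satisfies {\rm(i)} and is invariant under $K$, $N$ and the linear functions in $V_0$. Moreover, under $\lambda$, a function of $S$ and $y\in S$ which is invariant under the stabiliser of $y$ in $N$ depends only on $y$.
\end{lemma}

\begin{proof}
The groups $K$ and $N$ act through $\bG(\A)$, and the real translation by $e/\xi$ adds $e\cdot\theta+o(1)$ to $t$. This gives the invariance. By unfolding, the points of $g\Lambda_\Q$ have Haar intensity, and given a point $y$ the set is $y+h\Lambda_\Q$, with $h$ uniform in the compact space $\bH(\A)/\bH(\Q)$.

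Fix $h$, and prescribe $u$ modulo a power of $p$, and $s$, for a pair of points. The real component $m\ne0$ of their difference then runs over a coset of a lattice. Average over the direction of the first point. The probability that the pair lies in a given product of boxes is $(\xi R)^{-1}(G(m/R)+o(1))$, where $R$ is one of the radii and $G$ is compactly supported and almost everywhere continuous. This probability is always $O(1/(\xi|m|))$, since a linear form on $S^{d-1}$ has bounded density. The sum over $m$ is therefore a convergent Riemann sum, and we may replace it by the integral, which gives $\vol\otimes\vol$. This proves (i).

Let $f(y,S)$ be bounded, uniformly continuous, locally constant in the $p$-adic coordinates, and determined by a bounded window. For fixed $y$ it is a function of $h$, on which the stabiliser of $y$ acts through $n(a)$. By \eqref{e:gap}, its average over $|a|\le p^j$ is $L^2$-close to its mean $\psi(y)$ for large $j$, uniformly in the radii. The functions $\psi$ are equicontinuous, because the symmetries above move $y$ transitively within its label. Hence under $\lambda$ these averages converge to a function of $y$. Such $f$ are dense, and the last claim follows.
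\end{proof}

\begin{proof}[Proof of Theorems \ref{t:shell} and \ref{t:bt}]
Replace all the $R_i$ by $R_i+\sigma/\xi$, where $\sigma$ is uniform in $[0,L]$, $L\to\infty$ and $L=o(\xi R_i)$. Along a subsequence, the law of the process, regarded as a random function of $\sigma$, has a limit distribution $\varrho$. This is a translation-invariant measure on $\cM$. We claim that $\varrho$ is concentrated on the Poisson law.

We may assume that $\varrho$ is ergodic. Let $\Omega$ consist of pairs $(\lambda,S)$, where $\lambda$ has law $\varrho$ and $S$ has law $\lambda$. A function $v\in V_0$ acts on $\lambda$ through its constant term. By Lemma \ref{l:lim} a mark is a function of $(y,\lambda)$. The stabiliser of $y$ in $V_0$ contains functions with any constant term, so the mark does not depend on $\lambda$. Thus (ii) holds, and $\int\lambda\,d\varrho$ is the Poisson law by Theorem \ref{t:rig}. That law is $N$-ergodic and every $\lambda$ is $N$-invariant, which proves the claim.

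After conditioning on $X_0$, a Poisson limit is replaced by an absolutely continuous law which is invariant under the linear functions. By ergodicity it is again the Poisson law. Restricting to $s=0$ and taking one label, we obtain Theorem \ref{t:shell}; long intervals are cut into shorter ones.

Now take two labels. Away from the axes and the diagonal, the set of pairs $(R_1,R_2)$ is swept out by segments on which $R_1-R_2$ is constant. Hence, for bounded $f$ which is continuous almost everywhere for $\Pi$,
$$\frac1{T^2}\int_0^T\!\!\int_0^T\E\big[f(X_E)f(X_{E'})\big]\,dE\,dE'\longrightarrow(\E f(\Pi))^2.$$
So $T^{-1}\int_0^Tf(X_E)\,dE\to\E f(\Pi)$ in probability. By the second moment bound this extends to $f$ dominated by the number of points in a bounded interval. For the gaps, let $f$ count the points of $[0,1]$ which are followed by a gap longer than $\ell$.
\end{proof}

\subsection{Correlations of order at most three}
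From now on we work under the assumptions of Theorem \ref{t:rig}. A \emph{system} is a probability space with an ergodic action of $U$, and $\cI$ is its $\sigma$-algebra of $V_0$-invariant sets. A \emph{fibre} is the subset of $Y$ with a given $\theta$. An equivariant random measure $w$ on $Y$ is \emph{admissible} if $\E[w\,|\,\cI]=\vol$ and every fibre has mass at most one.

By (i), $S$ is admissible. Together with (ii) this shows that $\Omega$ is ergodic. Convex combinations and conditional expectations in joinings preserve admissibility. For a finite sum of admissible measures, the mass in a fibre sits at a single value of $u$. Indeed, the stabiliser in $N$ of one point moves any point with a different $u$ through infinitely many values of $s$, whereas the mass of the fibre is finite.

A \emph{wave} is a random signed measure $b$ on $S^{d-1}$ which is the projection of $\psi(y,\omega)\,w(dy)$. Here $w$ is a finite sum of admissible measures, and $\psi$ is bounded, compactly supported in $y$, and invariant under the stabiliser of $y$ in $U$ acting on $\omega$. We write $b_\theta$ for the atoms of $b$, and also write $b$ for its total mass. Multiplying a wave by a bounded function of the atoms of finitely many waves gives a wave. We put
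$$b\boxtimes b'=bb'-\sum_\theta b_\theta b'_\theta,$$
and we denote by $\|b\|_1$ the expected total variation of $b$.

Let $N_j\subset N$ be the subgroup with coefficients in $p^{-j}\Z_p$. For $\nu\in N_j$ put $\bar\nu=p^j\nu\in N_0$.

\begin{lemma}\label{l:radon}
The operator $f\mapsto\int f(u,-\bar\nu(u))\,du$ from $L^2(\Z_p^2\times\Z_p^2)$ to $L^2(N_0)$ is compact.
\end{lemma}

\begin{proof}
Expand $f=\sum_\chi f_\chi(u)\chi(s)$. Different characters have orthogonal images, and each contributes an operator of finite rank. If $\chi$ has order $p^k$, the image has squared norm
$$\iint f_\chi(u)\overline{f_\chi(u')}\,1\big[\chi(\Z_p(u-u')^\perp)=1\big]\,du\,du'\le p^{-k}\|f_\chi\|_2^2.\qedhere$$
\end{proof}

\begin{lemma}[Product formula]\label{l:prod}
If $b_1,\dots,b_r$ are waves and $r\le3$, then the restriction of $b_1\otimes\dots\otimes b_r$ to distinct directions has expected mass $\E b_1\cdots\E b_r$. In particular $\E b^2=(\E b)^2+\E\sum_\theta b_\theta^2$.
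\end{lemma}

\begin{proof}
We may assume that the waves are positive. Put $m_l(y,\omega)=\int\psi_l(y+t,\omega+t)\,dt$. By Birkhoff's theorem, the image of $T^{-1}m_lw_l$ under $y\mapsto(\theta,t/T)$ converges almost surely to $\beta_l(d\theta)\,dt$. The limit is unaffected by $V_0$, so $\beta_l=\E[b_l\,|\,\cI]$.

No three points of a sphere are collinear. Hence for distinct $\theta_l$ the forms $v\mapsto v(\theta_l)$ on $V_0$ are independent. Also $\psi_l(y_l+v,\omega+v)$ depends only on $v(\theta_l)$. The average of $\prod_l\psi_l(y_l+v,\omega+v)$ over the ball $|v|\le T$ is therefore
$$T^{-r}\prod_lm_l(y_l,\omega)\cdot\big(k(-t_1/T,\dots,-t_r/T)+o(1)\big),$$
where $k$ is the density of $(v(\theta_l))_l$ for $v$ uniform in the unit ball. Integrate over the $y_l$ and apply the pointwise ergodic theorem. This shows that $\E[b_1\otimes\dots\otimes b_r\,|\,\cI]=\beta_1\otimes\dots\otimes\beta_r$ off the diagonals.

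It remains to see that the mass of $\beta_l$ is constant. It equals $\int f(u,\omega)\,du$, where $f$ is bounded and $f(u,\omega+\nu)$ depends on $\nu$ only through $\nu(u)$. By Lemma \ref{l:radon}, the function $\nu\mapsto\beta_l(\omega+\nu)$ on $N_j$ is nearly invariant in $L^2$ under $N_{j-k}$ when $k$ is large, uniformly in $j$ and $\omega$. So it is $N$-invariant, hence constant.
\end{proof}

\subsection{Conditional intensities}
A \emph{factor} of $w$ is a measure $\E[w\,|\,\cB]$, where $\cB\subset\sigma(w)$ is invariant under $U\rtimes K$. A factor of a factor is a factor.

\begin{lemma}\label{l:hom}
Let $w$ be a factor of $S$. On each label $i$, either $w=\vol$, or $w$ is a constant $\rho_i>0$ times a simple point process whose nonempty fibres are cosets of a fixed finite subgroup $C_i\subset D$. Up to translation in $(t,s)$, the restrictions of $w$ to its fibres of positive mass have finitely many shapes.
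\end{lemma}

\begin{proof}
For $y\in S$, restrict $w$ to the fibre of $y$ and translate by $-(t,s)$. This is a $K$-invariant mark with values in the finite measures on $I\times\R\times D$. By (ii) it is a constant $\pi_i$ on the label $i$. The same then holds at $w$-almost every point. The part of $\pi_i$ with label $i$ looks the same from almost all of its points, so it is zero or a Haar measure on a compact subgroup of $\R\times D$. If it is zero, then $w$ gives no mass to single fibres on this label, and it is deterministic by Lemma \ref{l:prod}.
\end{proof}

We call the fibres of positive mass the \emph{planes} of $w$, and their shapes \emph{types}. A plane has a direction $(\theta,u)$, a type, and a position $(t,s)\in\R\times D/C$, where the finite group $C$ depends on the type. By (ii), \emph{a mark on the planes which is measurable with respect to $w$ depends only on the direction and the type.}

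\subsection{The second variation}
Suppose from now on that $S$ is not Poisson. Then there is a $K$-finite $\phi\in C_c(Y)$ with $0\le\phi\le\frac12$ and $\E\prod_{y\in S}(1-\phi(y))\ne e^{-\vol(\phi)}$. For admissible $w$, let $a$ be the wave given by $\phi w$, and let $a^c$ be the mass of its continuous part. Put
$$F(w)=e^{-a^c}\prod_\theta(1-a_\theta),\qquad J(w)=\E F(w).$$
Thus $J(S)\ne J(\vol)$.

We fix a $K$-invariant Hilbert norm $\|w\|^2=\sum_k\E\,w(\phi_k)^2$. The $\phi_k$ run through orthonormal bases of finite-dimensional $K$-invariant subspaces of $C_c(Y)$, each supported on one label. Their span is dense and contains $\phi$, and they are scaled so that the series converges uniformly over admissible $w$.

Let $w',w''$ be admissible, with waves $a',a''$, and put $\delta=a''-a'$. Along the segment $w_\lambda$ from $w'$ to $w''$ we have
\begin{equation}\label{e:der}
\partial_\lambda F=-F\,b,\qquad\partial_\lambda^2F=F\;b\boxtimes b,\qquad b(d\theta)=\frac{\delta(d\theta)}{1-(a_\lambda)_\theta}.
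\end{equation}
Since $\E\delta=0$, Lemma \ref{l:prod} gives $\E b^2\ll\|w''-w'\|^2$. So $F$ is a Lipschitz map into $L^1$. The derivative $DJ_{w'}$ is a bounded linear functional, and its value at $w''-w'$ is unchanged if we condition $w''$ on a $\sigma$-algebra containing $\sigma(w')$.

Planes of small weight must be treated separately. For $\tau>0$ put
$$\|w''-w'\|_\tau^2=\E\sum_{\theta:\ a'_\theta,\,a''_\theta\le\tau}\delta_\theta^2,\qquad\Theta(w)=\E\sum_\theta h(a_\theta),$$
where $h(0)=h'(0)=0$ and $h''=1_{[0,\tau]}$. Then $0\le\Theta\ll\tau$, and by convexity
\begin{equation}\label{e:conv}
\tfrac12\|w''-w'\|_\tau^2\le\Theta(w'')-\Theta(w')-D\Theta_{w'}(w''-w').
\end{equation}
The functional $D\Theta_{w'}$ has the two properties just stated for $DJ_{w'}$.

\begin{lemma}\label{l:var}
For admissible $w$ and $0<\tau<1$ there is a compact quadratic form $\mathcal Q_w$ of norm $O(1/\tau)$ with the following property. If $w',w''$ are admissible and within distance $r$ of $w$, and $\Delta=w''-w'$, then
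$$J(w'')-J(w')-DJ_{w'}(\Delta)=\mathcal Q_w(\Delta)+O(\|\Delta\|\,\|\Delta\|_\tau)+o(1)\|\Delta\|^2.$$
Here $o(1)$ tends to zero as $r\to0$ for fixed $\tau$. The error terms are uniform over all systems and over the $K$-translates of $\phi$.
\end{lemma}

\begin{proof}
Split $\delta=\delta^1+\delta^2+\delta^3$. The part $\delta^1$ lives on the directions with $a_\theta\ge\tau/2$, the part $\delta^2$ on the other directions with $\max(a'_\theta,a''_\theta)>\tau$, and $\delta^3$ is the rest. The number $n$ of directions of the first kind has mean $O(1/\tau)$, and $\E n^3=O_\tau(1)$ by Lemma \ref{l:prod}. The number of the second kind has mean $O(r^2/\tau^2)$.

Regard constants as waves without atoms. Write $b=\beta+e+e'$ in \eqref{e:der}, where
$$\beta=\frac{\delta^1}{1-a}-\E\delta^1,\qquad e'=\frac{\delta^3}{1-a_\lambda}-\E\delta^3.$$
By Cauchy--Schwarz and Lemma \ref{l:prod},
$$\|\beta\|_1\ll\tau^{-1/2}\|\Delta\|,\qquad\|e\|_1=o(1)\|\Delta\|,\qquad\E e'^2\ll\|\Delta\|_\tau^2.$$
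For any two waves, $\E|b\boxtimes b'|$ is at most $\|b\|_1\|b'\|_1$, and also at most $2(\E b^2\,\E b'^2)^{1/2}$. We use the second bound to remove $e'$ and the first to remove $e$. Thus we may replace $b\boxtimes b$ by $\beta\boxtimes\beta$ in Taylor's formula.

The variables $\beta\boxtimes\beta/\|\Delta\|^2$ are uniformly integrable for fixed $\tau$. Indeed, the atoms of $\delta^1$ larger than $M\|\Delta\|$ have expected total variation $O(\|\Delta\|/M)$, and the others contribute $O_\tau(M^2(n+1)^2)$. Since $\E|F(w_\lambda)-F(w)|\ll r$, we may also replace $F(w_\lambda)$ by $F(w)$. This proves the formula with $\mathcal Q_w(\Delta)=\frac12\E[F(w)\,\beta\boxtimes\beta]$.

Consider the finite measure space of pairs $(\theta,\omega)$ with $a_\theta\ge\tau/2$, with the $\sigma$-algebra of sets invariant under the stabiliser of the fibre. The map $\Delta\mapsto\delta^1$ is bounded into its $L^2$-space, and $\mathcal Q_w$ comes from a bounded bilinear form on its $L^1$-space. Such a form has a bounded kernel, so it is Hilbert--Schmidt on $L^2$.
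\end{proof}

\section{A rigid factor}\label{s:factor}

\subsection{Choosing the factor}
Fix $\eta>0$ so small that $\Psi(w)=|J(w)-J(\vol)|-\eta\|w\|^2$ is positive at $S$. Put $w_0=S$. Among the factors $w'$ of $w_k$ with $\Psi(w')\ge\Psi(w_k)$, choose $w_{k+1}$ with norm within $2^{-k}$ of the infimum. This is a reverse martingale, and we denote its limit by $w$. Then $w\ne\vol$, so $w$ has planes. By construction,
\begin{equation}\label{e:max}
|J(w)-J(w')|>\eta\|w-w'\|^2\qquad\text{for every factor }w'\ne w\text{ of }w.
\end{equation}

\begin{lemma}\label{l:nss}
The factors $w'\ne w$ of $w$ stay at a positive distance from $w$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:hom} to $w$ and $w'$. If $w'$ is close to $w$, then $C_i'=C_i$ on every label where $w\ne\vol$. Otherwise $w'$ would be invariant there under one of the finitely many minimal subgroups of $D$ properly containing $C_i$, and $w$ is not. On such a label, $w'$ is therefore obtained from $w$ by adding fibres of the same shape and lowering $\rho_i$ to $\rho_i'$. Both $\|w-w'\|^2=\|w\|^2-\|w'\|^2$ and the intensity of $|w-w'|$ are then comparable to $\sum_i(1-\rho_i'/\rho_i)$. Since $DJ_{w'}(w-w')=0$, \eqref{e:der} gives $|J(w)-J(w')|\ll\|w-w'\|^4$. This contradicts \eqref{e:max} when $w'$ is close to $w$.
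\end{proof}

\subsection{Local compactness}
A \emph{copy} is an equivariant random measure, on any system, with the same law as $w$.

\begin{lemma}\label{l:lc}
There is $r>0$ such that, on any system, every set of copies of diameter at most $r$ is precompact. The size of an $\eps$-separated set of this kind is bounded in terms of $\eps$.
\end{lemma}

\begin{proof}
Suppose that for arbitrarily small $r$ there are copies $x_1,x_2,\dots$, within $r$ of each other, with no convergent subsequence. After passing to a subsequence, $f(x_i)$ converges weakly for every $f\in L^2(\sigma(w))$. Call the limit $Bf$. Then $B$ is a $U$-equivariant Markov operator, and
$$P=\int_Kk^{-1}B^*Bk\,dk$$
is a Markov operator on $L^2(\sigma(w))$ which commutes with $U\rtimes K$ and satisfies $0\le P\le1$. We apply these operators to random measures through test functions. They are conditional expectations in joinings, so they preserve admissibility.

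Put $\cE(f)=\langle(1-P)f,f\rangle$. If the measure $f$ is $K$-equivariant, then $\|f(x_i)-Bf\|^2\to\cE(f)$. In particular $0<\cE(w)\le r^2$.

Let $f=P^lw$ and $g=Pf$, so that $\cE(f)\le r^2$. We apply Lemma \ref{l:var} and \eqref{e:conv} twice, with base point $Bf$, and let $i\to\infty$. For the pair $(w',w'')=(Bf,f(x_i))$, the difference tends weakly to zero. So the linear and quadratic terms disappear. For the pair $(g(x_i),Bf)$, the difference tends weakly to $B(f-g)$, and its squared norm tends to $\|B(f-g)\|^2+\cE(g)\le2\cE(f)$. The quadratic term is then $O(\|f-g\|^2/\tau)$. Conditioning on $x_i$ shows that the linear terms tend to $DJ_g(B^*Bf-g)$ and $D\Theta_g(B^*Bf-g)$.

Now average over the $K$-translates of $\phi$. This does not change $J$ or $\Theta$ at $f$ and $g$. It replaces $B^*B$ by $P$ in the linear terms, which therefore vanish. We obtain
$$|J(f)-J(Pf)|\ll\cE(f)^{1/2}\big(\Theta(f)-\Theta(Pf)\big)^{1/2}+o(1)\,\cE(f)+\tau^{-1}\|f-Pf\|^2.$$
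By the spectral theorem,
$$\sum_l\cE(P^lw)\le\|w\|^2,\qquad\sum_l\|(1-P)P^lw\|^2\le\cE(w)\le r^2.$$
Moreover $P^lw$ converges to the conditional expectation $w'$ of $w$ on the $\sigma$-algebra fixed by $P$. This is a factor, and $w'\ne w$ because $\cE(w)>0$. Summing over $l$ gives
$$|J(w)-J(w')|\ll\tau^{1/2}+o(1)+r^2/\tau.$$
Let $r\to0$ and then $\tau\to0$. By \eqref{e:max}, $w'\to w$, contrary to Lemma \ref{l:nss}.

If there were arbitrarily large $\eps$-separated sets, we could join their systems over one member of each and pass to an ergodic component. This would contradict the first claim.
\end{proof}

\subsection{The group of self-joinings}
Start with a copy $x_0$. For each $\eps=1/k$, take a system on which the ball of radius $r/2$ about $x_0$ contains an $\eps$-separated set of the largest possible size. Join these systems over $x_0$ and pass to an ergodic component. Repeat this around each new copy, countably many times. Let $\cC$ be the closure of the set of copies so obtained, and let $\Omega_0$ be the system which they generate. By maximality, $\cC$ is \emph{saturated}: a copy on an ergodic extension of $\Omega_0$ which is at distance less than $r/2$ from $\cC$ belongs to $\cC$. We take the balls to be open, so that any two points of $\cC$ are joined by a chain with steps shorter than $r/2$.

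Let $\widetilde\cA$ be the group of pairs $(T,k)$ of the following kind. Here $k\in K$, the map $T$ is an automorphism of $\Omega_0$ which normalises the action of $U$ as $k$ does, and $x\mapsto k^{-1}x\circ T$ preserves $\cC$. Let $\cA$ be the subgroup with $k=1$. Since $\cC$ is chain connected and has compact balls of a fixed radius, its isometry group is locally compact and acts properly. The group $\widetilde\cA$ is closed in $\mathrm{Isom}(\cC)\times K$. So it is locally compact, and the stabiliser $\widetilde K$ of $x_0$ is compact.

Consider an ergodic self-joining of $\Omega_0$ which identifies a member of the first $\cC$ with a member of the second. By saturation the two families coincide, so the joining is the graph of an element of $\cA$. The same applies when one action is twisted by $k\in K$. Applying this to the components of relatively independent joinings gives three facts:
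\begin{itemize}
\item $\cA$ is transitive on $\cC$;
\item $\widetilde K$ maps onto $K$;
\item a function invariant under $\cA\cap\widetilde K$ is a function of $x_0$.
\end{itemize}

Let $\widetilde\cA_1\supset\widetilde K$ be an open, almost connected subgroup, and put $\cA_1=\widetilde\cA_1\cap\cA$. The orbit $\cA_1x_0$ is open in $\cC$.

\begin{lemma}\label{l:lie}
The group $\cA_1$ acts on $\cA_1x_0$ through a Lie group $L$.
\end{lemma}

\begin{proof}
By the Gleason--Yamabe theorem \cite{MZ}, $\widetilde\cA_1$ has arbitrarily small compact normal subgroups $C$ with Lie quotient. Let $\bar x$ be the average of the orbit $(C\cap\cA)x_0$. It is the conditional expectation of $x_0$ on the $(C\cap\cA)$-invariant sets. It is also fixed by $\widetilde K$, so it is a $K$-equivariant function of $x_0$. Thus $\bar x$ is a factor of $x_0$. For small $C$, Lemma \ref{l:nss} gives $\bar x=x_0$. Hence $C\cap\cA$ fixes $x_0$, and by normality it fixes the whole orbit.
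\end{proof}

We let $L$ act on the system generated by $\cA_1x_0$, and we denote the stabiliser of $x_0$ by $\Gamma$. It is a compact Lie group. The identity components are denoted by $L^0$ and $\Gamma^0$.

\subsection{Small self-joinings are translations}

\begin{proposition}\label{p:gap}
There are a space $Z$, a finite-dimensional space $V\supset V_0$ of functions on $Z$, and a point process $x$ with points $(z,t,s)$, with the following properties.
\begin{enumerate}
\item[(a)] $Z$ is a finite disjoint union of \emph{classes} $\Sigma_\kappa\times O_\kappa$. Here $O_\kappa\subset\Z_p^2$ is a ball of radius $p^{-j_1}$, and $\Sigma_\kappa$ is a compact connected analytic manifold fibred over $S^{d-1}$. On this class $s\in D/C_\kappa$, with $C_\kappa$ finite.
\item[(b)] On each class the functions in $V$ are analytic and independent of $u$. The evaluation map $\Sigma_\kappa\to V^*$ is an immersion onto an orbit of a compact linear group.
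\item[(c)] The law $\mu$ of $x$ is invariant under $V\times N$ and ergodic under $U$. Its intensity has a positive smooth density, and no two points have the same $\theta$.
\item[(d)] There is $\eps_0>0$ such that the following holds for every ergodic $U$-joining $(x,x')$ of $\mu$ with itself. If all but a proportion $\eps_0$ of the points of $x$ have a point of $x'$ with the same $z$ and $s$ and with $|t-t'|\le\eps_0$, then $x'=x+v$ for some $v\in V$.
\end{enumerate}
\end{proposition}

The points of $x$ will be the planes of $x_0$ with some marks attached. We continue to call them planes, and Lemma \ref{l:prod} applies to them.

\begin{proof}
\emph{Step 1: $L^0$ moves planes only in the coordinate $t$.} For a plane $y$ of $x_0(\omega)$ and $g\in L^0$, let $\Phi(g)$ be the restriction of $x_0(g\omega)$ to the fibre of $y$. Let $[\Phi]$ be the class of this measurable function of $g$ modulo translations of $(t,s)$. It is a mark. The group $L^0$ acts on such classes by right translation.

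The set of values of this mark at the points $(y,\gamma\omega)$, $\gamma\in\Gamma$, is measurable with respect to $x_0$. It therefore depends only on the direction and the type of $y$. So for a given direction, $[\Phi]$ lies in a fixed finite union of $\Gamma^0$-orbits.

Since $x_0\circ g\to x_0$ as $g\to1$, the set of $g$ with $\Phi(g)\ne0$ has positive Haar measure for almost every plane. For almost every such $g$, the class $g[\Phi]$ is the mark of a plane of $x_0(g\omega)$ with the same direction. Hence some $\Gamma^0$-orbit has positive measure in the connected manifold $L^0[\Phi]=L^0/L_y$. This orbit is open and compact, so $L^0=\Gamma^0L_y$.

Now $\Phi$ is left $\Gamma^0$-invariant, and right translation by $L_y$ only translates its values. It follows that $\Phi(g)$ is the original plane translated by a continuous function $c_y(g)$, which is real because $L^0$ is connected. Since $x_0(g\omega)$ has the same intensity of planes as $x_0(\omega)$, it has no other planes.

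\emph{Step 2: the displacements span a finite-dimensional space.} Let $W$ be the $L^2$-space of functions of $(\theta,u,[\Phi])$. The group $L^0$ acts on it unitarily, and $c$ is a cocycle with values in $W$ which vanishes on $\Gamma^0$. Each $c(g)$ is bounded. Indeed, the $\widetilde K$-orbit of $(\theta,u,[\Phi])$ is a $K$-invariant mark of $x_0$, so only finitely many such orbits occur.

By Step 1, every $\Gamma^0$-invariant vector of $W$ is $L^0$-invariant. This has the following consequence:
\begin{equation}\label{e:cob}
\parbox{0.85\textwidth}{if, on a subrepresentation without invariant vectors, $c$ is a limit of coboundaries $g\mapsto gh_k-h_k$, then $c=0$ there.}
\end{equation}
Indeed, averaging $\gamma h_k-h_k\to0$ over $\Gamma^0$ gives $h_k\to0$.

Next we show that $L^0$ is amenable. Since $L_y/(L_y\cap\Gamma^0)\cong L^0/\Gamma^0$ is connected, $L_y$ has finitely many components. So $L^0/L_y^0$ is compact. The space $L^0/L_y$ carries an invariant probability measure. By the Borel density theorem, a connected noncompact simple subgroup $L'\subset L^0$ therefore normalises $L_y^0$. The normaliser of $L_y^0$ is compact modulo $L_y^0$, so $L'\subset L_y^0$. Then $c_y$ is a homomorphism $L'\to\R$, hence zero, and $L'\subset\Gamma$. This is impossible, so $L^0$ is amenable.

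A connected amenable Lie group has only finitely many irreducible unitary representations with nonzero reduced first cohomology, and they are finite-dimensional \cite{De,Mar}. A direct integral of the other irreducible representations has zero reduced cohomology \cite{Gu}. By \eqref{e:cob}, $c$ takes its values in finitely many isotypic components of finite-dimensional representations. So $W_0=\operatorname{span}c(L^0)$ is finite-dimensional.

Let $L_1$ be the identity component of the kernel of the action of $L^0$ on $W_0$, and put $V=c(L_1)$. This is an invariant subspace containing $V_0$. Consider the orthogonal complement of $V+W_0^{\Gamma^0}$ in $W_0$. There $c$ induces a cocycle of the reductive Lie algebra of $L^0/L_1$, which acts semisimply and without invariant vectors. Such a cocycle is a coboundary. By \eqref{e:cob},
\begin{equation}\label{e:W0}
W_0=V+W_0^{\Gamma^0}.
\end{equation}

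\emph{Step 3: the marked process.} Attach to each plane of $x_0$ the evaluation functional in $W_0^*$. Let $z$ consist of this functional, the direction and the type. This defines $x$. The group $L_1$ acts on $x$ by the translations in $V$, which gives (c).

The set $Z$ of values of $z$ is a finite union of $\widetilde K$-orbits. The kernel of the action of $\widetilde K$ on $S^{d-1}\times W_0^*$ has Lie quotient, so it acts on $u$ through an open subgroup of $\Z_p^2$. This gives (a), with $\Sigma_\kappa$ an orbit of the identity component of $\widetilde K$. The components of the fibres of $\Sigma_\kappa\to S^{d-1}$ are $\Gamma^0$-orbits. So a tangent vector killed by $V\supset V_0$ is also killed by $W_0^{\Gamma^0}$, and \eqref{e:W0} gives (b).

For (d), lift both marginals to $\Omega_0$ and take an ergodic component. If $\eps_0$ is small, the two copies of $x_0$ are close. By saturation, the joining is the graph of some $T\in\cA$ which moves $x_0$ little. So $T$ acts as an element of $L^0\Gamma$ with small displacement. It fixes the evaluation functional on most of each class, and hence acts trivially on $W_0$ by analyticity. The displacements of the elements of $L^0\Gamma$ which act trivially on $W_0$ form a closed subgroup of $W_0$ with identity component $V$. Its small elements lie in $V$.
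\end{proof}

\section{Comparing configurations at all scales}\label{s:scales}

We finish the proof of Theorem \ref{t:rig} by showing that no process has the properties in Proposition \ref{p:gap}. We may assume that $\eps_0$ is small compared with the measure of each class. We use repeatedly that the supremum of a function in $V$ on a class is bounded by a constant times its mean modulus on any set filling half of the class.

\subsection{Deformations}
Let $\fh$ be the Lie algebra of vector fields $A=X+\beta t\partial_t$ such that
$$Av:=Xv-\beta v\in V\qquad\text{for all }v\in V.$$
Here, on each class, $X$ is a vector field and $\beta$ is a function on $\Sigma_\kappa$. Since $1\in V$, property (b) shows that the field is determined by this endomorphism of $V$. The group $\cH$ generated by $\fh$ acts on planes, normalises $V$, and commutes with $N$. It need not preserve $\mu$.

The next lemma is where the curvature is used.

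\begin{lemma}\label{l:kill}
Let $c$ be a bounded measurable map from an open convex subset of $V$ to $V$. Suppose that for almost every $z$ there are functions $a_z:\R\to\R$ and $\zeta_z:\R\to T_z\Sigma_\kappa$ with
$$c(v)(z)=a_z(v(z))+dv_z\big(\zeta_z(v(z))\big)\qquad\text{for almost every }v.$$
Then $c(v)=c_0+Av$ almost everywhere, for some $c_0\in V$ and $A\in\fh$.
\end{lemma}

\begin{proof}
The hypothesis is linear and translation invariant, so we may mollify and assume that $c$ is smooth. Differentiating along the hyperplanes $v(z)=\text{const}$ shows that $Dc$ takes values in $\fh$. It also shows that $B=D^2c$ satisfies $B(v,v')(z)=0$ whenever $v(z)=v'(z)=0$. Hence
$$B(v,v')=v\,\ell(v')+v'\ell(v),$$
where $\ell(v)$ is a function on $Z$ depending linearly on $v$. Since $B(1,\cdot)\in\fh$, we have $\ell(v)=Xv-\beta v$ for some $X$ and $\beta$.

Fix a class, and take the Zariski closure of the image of $\Sigma_\kappa$ in the complex projective space of $V^*$. It is irreducible, and $\ell(v)=B(v,v)/2v$ is a rational function on it. The identity
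$$\ell(v)=\frac{B(v,v')}{v'}-\frac{v\,B(v',v')}{2v'^2}$$
shows that it is regular wherever some $v'$ is nonzero, that is, everywhere. So $\ell(v)$ is constant on the class. In particular $\beta=-\ell(1)$ is constant. Evaluating at a maximum and at a minimum of a nonconstant $v$ gives $\beta=0$. Evaluating any $v$ at a critical point then gives $\ell(v)=0$. Thus $B=0$.
\end{proof}

\begin{lemma}\label{l:dim}
Let $e=\dim\Sigma_\kappa$. Let $m$ and $n$ be the dimensions of the restrictions of $V$ and $\fh$ to the class $\kappa$. Then $n<em$.
\end{lemma}

\begin{proof}
The compact manifold $\Sigma_\kappa$ is immersed in an affine hyperplane of $\R^m$, so $m\ge e+2$. Its image spans a proper convex cone with nonempty interior, and $\cH$ preserves this cone. The stabiliser of an interior point is relatively compact. It therefore acts on the projectivised image by isometries of some metric, with discrete kernel. Hence $n\le m+e(e+1)/2$. Since $e\ge d-1\ge2$, we have $(e-1)m\ge(e-1)(e+2)>e(e+1)/2$.
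\end{proof}

\subsection{From one scale to the next}
Fix a large $j$. We consider only planes with $s\in p^{-j}\Z_p^2$, and we put $\bar s=p^js$. Two planes of the same class are \emph{aligned} if $s+\nu(u)=s'+\nu(u')$ for all $\nu\in N_j$. We say that $x'$ \emph{shadows $x$ at scale $T$} if all but a proportion $\eps$ of the planes of $x$ with $|t|\le T$ have an aligned plane in $x'$ with
$$|t-t'|+T\dist(z,z')\le\eps.$$
The distance is measured in $\Sigma_\kappa$, and $\eps$ is a small constant fixed below.

A \emph{piece} is the set of planes with a given class and a given $\bar s\bmod p^{j_1}$. A \emph{correction} is a map $g$ of planes such that, for each $\bar\nu\in N_0$, a single element of $\cH\ltimes V$ agrees with $g$ on all the pieces $(\kappa,-\bar\nu(O_\kappa))$. Corrections form a group. In a bounded window, a translate of $gx$ by an element of $V\times N_j$ is thus governed by one element of $\cH\ltimes V$.

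Let $\mu_x$ be the $V$-ergodic component of $x$. By the ergodic theorems for $V$ and $N$, and the theorems of Egorov and Lusin, there are compact sets $\cG_j$ of measure at least $\frac12$ on which the following hold uniformly.
\begin{itemize}
\item Let $j$ and $\nu\in N_j$ be fixed, let $v/T$ be uniform in a fixed ball, and let $T\to\infty$. Then $x+(v,\nu)$ converges in law to $\mu_{x+\nu}$ and becomes independent of $v/T$. The first two moments of the counts in bounded sets converge. The planes of $x$ equidistribute in the coordinates $(z,t/T,s)$.
\item Let $\nu$ be uniform in $N_j$, and let $j\to\infty$. Then a sample of $\mu_{x+\nu}$ converges in law to $\mu$ and becomes independent of $\bar\nu$.
\end{itemize}
These statements remain true for $gx$, if $g$ is a correction whose $\cH$-parts tend to the identity and whose $V$-parts are $o(T)$.

\begin{proposition}\label{p:step}
There is $q>1$ such that, for every small $\eps$, every sufficiently large $j$ and then every sufficiently large $T_0$, the following holds. Let $x,x'\in\cG_j$ and $T\ge T_0$. Let $g$ be a correction with $\cH$-parts within $T_0^{-1/2}$ of the identity and $V$-parts of size at most $T^{1/2}$. If $gx'$ shadows $x$ at scale $T$, then $g_1gx'$ shadows $x$ at scale $qT$, for a correction $g_1$ with $\cH$-parts within $1/T$ of the identity and $V$-parts of size at most one.
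\end{proposition}

\begin{proof}
Normalise the intensity on $Z$ to be a probability measure, and put
$$\cO=\big\{\bar v\in V:\ \sup|\bar v|<2,\ \ |\{z:|\bar v(z)|\ge1\}|<\eps_0/4\big\}\times N_0.$$
This is an open set. A point $(z,\bar t,\bar s)$ defines the \emph{section} of $\cO$ on which $\bar v(z)=-\bar t$ and $\bar\nu(u)=-\bar s$. The function $\bar v=-\bar t(1+\theta\cdot\theta_z)/2$ shows that, for some $q>1$, all sections with $|\bar t|\le q$ are nonempty. By compactness their measures are bounded below. This fixes $q$.

\emph{Step 1: passing to a limit.} Suppose that the statement fails for arbitrarily large $j$, and for each such $j$ for arbitrarily large $T_0$. Write $x''=gx'$. For a plane of $x$, choose the aligned plane of $x''$ which minimises $|t-t'|+T\dist(z,z')$. Record the \emph{offset}
$$(a,\zeta)=\big(t'-t,\ T(z'-z)\big),$$
regarded as a point of the one-point compactification of $\R\times T_z\Sigma_\kappa$. We pass to subsequential limits, first as $T\to\infty$ and then as $j\to\infty$.

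The rescaled planes $(z,\bar t,\bar s)$, where $\bar t=t/T$, and their offsets have a limit distribution $\pi$. Translate both $x$ and $x''$ by $(v,\nu)$, and condition on $\bar v=v/T$ and $\bar\nu$. For almost every $(\bar v,\bar\nu)$ we obtain an invariant joining of $\mu$ with itself, in which the planes of the first copy carry offsets. A plane with finite offset has a partner with the same $z$ and $s$, displaced in $t$ by
\begin{equation}\label{e:disp}
a+d\bar v_z(\zeta).
\end{equation}

We claim that on almost every ergodic component of this joining, the offsets in the direction $z$ have law $\pi(\,\cdot\mid z,-\bar v(z),-\bar\nu(u))$. For fixed $j$, take two sums over planes with disjoint ranges of $\theta$. The computation in Lemma \ref{l:prod} shows that the mean of their product is the product of the corresponding integrals of $\pi$ at level $j$. By Lemma \ref{l:radon} and the smoothing in $\bar v$ produced by integrating over $z$, these integrals converge in $L^2_{\rm loc}$ as $j\to\infty$. The identity therefore persists in the limit, also after translating one of the sums by an element of $U$. The conditional intensities are bounded by the intensity of $\mu$, so nearby directions contribute negligibly. Their variance is thus zero, as claimed.

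\emph{Step 2: most of the joinings are translations.} For $|\bar t|\le1$ let $f(z,\bar t,\bar s)$ be the conditional mean of $\min(1,|a|+|\zeta|)$, and put $f=0$ elsewhere. By assumption $\|f\|_1\ll\eps$. Put
$$\cR f(\bar v,\bar\nu)=\int_Zf\big(z,-\bar v(z),-\bar\nu(u)\big)\,dz.$$
Let $\cD\subset\cO$ be the set where $\cR f$ is below a small constant depending on $\eps_0$. On $\cD$, Proposition \ref{p:gap}(d) applies to every component. So the second copy is the first translated by some $c\in V$, and \eqref{e:disp} gives
\begin{equation}\label{e:c}
\sup|c|\ll\cR f(\bar v,\bar\nu),\qquad\sup|c|<\tfrac14.
\end{equation}

\emph{Step 3: a plane keeps its partner.} We claim that the offset is finite for almost every plane with $|\bar t|\le q$ whose section has at least two thirds of its measure in $\cD$.

Take a plane $y$ whose offset tends to infinity. Take a translation $(v,\nu)$ which brings $y$ into the window $\{|t|\le1,\ s=0\}$ and has $(\bar v,\bar\nu)\in\cD$. By Step 2, $x''$ has a plane $y'$ of nearly the same direction, displaced from $y$ there by approximately $(c(z),0)$. Since the offset of $y$ is large, either $T\dist(z,z')\to\infty$ or the two planes are not aligned. In the first case there is $v_0\in V$ of size $o(T)$ with $v_0(z)=0$ and $v_0(z')=1$. In the second case there is $\nu_0\in N_j$ with $\nu_0(u)=0$ and $\nu_0(u')$ of order $p$ in $D/C_\kappa$.

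Add this element, chosen in terms of $y$ and $y'$ only, to $(v,\nu)$. This leaves $y$ in the window, and places $y'$ at a displacement which is impossible on $\cD$. The resulting map of triples $(y,y',(v,\nu))$ is injective and preserves measure. In the limit, a plane has at most one partner with the same $\theta$. So the planes with infinite offset and $|\bar t|\le q$ meet $\cD$ in no more measure than they meet $\cO\setminus\cD$. The argument applies within any open set of $(z,\bar t,\bar s)$, and the claim follows.

\emph{Step 4: all offsets are small.} Let $\cR'$ denote averaging over sections. If $\cR'\cR f$ is small at $(z,\bar t,\bar s)$, then Step 3 applies. The affine function \eqref{e:disp} equals $c(z)$ on two thirds of the section, and \eqref{e:c} bounds it there. Hence, whether or not $\cR'\cR f$ is small,
$$\min(1,|a|+|\zeta|)\ll\cR'\cR f\qquad\text{almost everywhere on }|\bar t|\le q.$$
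Applying this inequality twice, we may replace its right side by $(\cR'\cR)^2f$.

The kernel of $(\cR'\cR)^2$ is absolutely continuous, uniformly in the starting point. Indeed, the two new directions $z',z''$ are sampled from $Z$. The final $\bar t$ has bounded density when $\theta''$ is away from $\theta'$. The final $\bar s$ differs from the initial one by $a'(u'-u)^\perp+a''(u''-u')^\perp$, with $a',a''$ uniform in $\Z_p$. This has bounded density unless $u,u',u''$ are nearly collinear. Since $0\le f\le1$ and $\|f\|_1\ll\eps$, the offsets with $|\bar t|\le q$ tend to zero uniformly as $\eps\to0$.

\emph{Step 5: the correction.} Proposition \ref{p:gap}(d) now applies whenever $\sup|\bar v|<q$. By Step 1 the translation $c(\bar v,\bar\nu)$ is the same on all components, and it is given by \eqref{e:disp}. By Lemma \ref{l:kill}, $c=c_0+A\bar v$, where $c_0$ and $A=X+\beta t\partial_t$ are small and depend on $\bar\nu$. So the offset at $(z,\bar t,-\bar\nu(u))$ is
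$$\big(c_0(z)+\beta(z)\bar t,\ X(z)\big).$$
This is the offset produced by $\exp(A/T)$ followed by translation by $c_0$.

In particular, the restriction of $(A,c_0)$ to a class $\kappa$ is invariant under the stabiliser in $N_0$ of almost every $u\in O_\kappa$. These stabilisers generate $\{\bar\nu:\bar\nu(O_\kappa)\subset p^{j_1}\Z_p^2\}$. The maps therefore fit together into a correction. Let $g_1$ be its inverse. After applying $g_1$, the offsets with $|\bar t|\le q$ tend to zero in measure along our sequence. So $g_1gx'$ eventually shadows $x$ at scale $qT$, a contradiction.
\end{proof}

\subsection{Counting returns}
Fix a class $\kappa$, with $e,m,n$ as in Lemma \ref{l:dim}, and fix one of its pieces. Take $\eps$ small compared with the proportion of planes in this piece, and take $j$ and $T_0$ from Proposition \ref{p:step}. By separability, there is $\cG\subset\cG_j$ of positive measure in which any two configurations shadow each other at scale $T_0$.

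Let $T=q^kT_0$. Iterating Proposition \ref{p:step}, we find for any $x,x'\in\cG$ a correction $g$ such that $gx'$ shadows $x$ at scale $T$. Its $\cH$-parts are within $O(1/T_0)$ of the identity, and its $V$-parts are $O(\log T)$.

Choose $\lambda>1$ with $n/m<\lambda<e$, and a large constant $M$. Call a plane \emph{crowded} if another plane of its class has $|t|\le MT^\lambda$ and lies within $M/T$ of it in $\Sigma_\kappa$. By Lemma \ref{l:prod}, the expected number of crowded planes with $|t|\le2T$ is $O(T^{1+\lambda-e})=o(T)$. Let $\cG_T\subset\cG$ be a subset of relative measure $1-o(1)$ on which this number is $o(T)$. Fix $x_*\in\cG_T$. By $V$-invariance and Fubini's theorem, there is a configuration $x$ for which
$$\mathcal V=\{v\in V:\ |v|\le T^\lambda,\ x+v\in\cG_T\}$$
has volume $\gg T^{\lambda\dim V}$.

For $v\in\mathcal V$ choose a correction $g_v$ such that $g_v(x+v)$ shadows $x_*$ at scale $T$. Partition $\mathcal V$ according to the action of $g_v$ on our piece, recording the $\cH$-part to accuracy $1/T$ and the $V$-part to accuracy one. There are $O(T^n(\log T)^m)$ cells.

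Let $v,v'$ lie in the same cell. Take a plane of $x_*$ in our piece with $|t|\le T$. For most such planes, shadowing provides planes $y_1,y_2$ of $x$ with
$$\dist(z_1,z_2)\ll1/T,\qquad t_1+v(z_1)=t_2+v'(z_2)+O(1).$$
Few planes of $x_*$ are crowded, so the assignment of $y_1$ is injective after discarding $o(T)$ planes. Unless $y_1+v$ is crowded in $x+v$, we have $y_1=y_2$, and then $(v-v')(z_1)=O(1)$. The planes of $x_*$ are equidistributed, so this holds on a set of directions filling most of the class. Hence $v-v'$ is bounded on the class.

Each cell therefore has volume $O(T^{\lambda(\dim V-m)})$. Comparing with the volume of $\mathcal V$, we obtain
$$T^{\lambda m}\ll T^n(\log T)^m.$$
This is false for large $T$, because $\lambda m>n$. So $S$ is a Poisson process, and Theorem \ref{t:rig} is proved. \qed

\begin{thebibliography}{99}
\bibitem{ABR} C. Aistleitner, V. Blomer, M. Radziwi\l\l, \emph{Triple correlation and long gaps in the spectrum of flat tori}, J. Eur. Math. Soc. 26 (2024).
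\bibitem{BT} M. Berry, M. Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. London A 356 (1977).
\bibitem{BG} M. Bj\"orklund, A. Gorodnik, \emph{Central limit theorems in the geometry of numbers}, Electron. Res. Announc. Math. Sci. 24 (2017).
\bibitem{CLM} Z. Cheng, J. Lebowitz, P. Major, \emph{On the number of lattice points between two enlarged and randomly shifted copies of an oval}, Probab. Theory Related Fields 100 (1994).
\bibitem{CGG} L. Colzani, B. Gariboldi, G. Gigante, \emph{Variance of lattice point counting in thin annuli}, J. Geom. Anal. 31 (2021).
\bibitem{De} P. Delorme, \emph{1-cohomologie des repr\'esentations unitaires des groupes de Lie semi-simples et r\'esolubles}, Bull. Soc. Math. France 105 (1977).
\bibitem{EMM} A. Eskin, G. Margulis, S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori}, Ann. of Math. 161 (2005).
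\bibitem{FM} M. Fr\k{a}czyk, S. Machado, \emph{$\mathrm{ASL}_n(\Z)$ invariant random subsets of $\Z^n$}, arXiv:2605.16921.
\bibitem{GJ} S. Gelbart, H. Jacquet, \emph{A relation between automorphic representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).
\bibitem{Gu} A. Guichardet, \emph{Cohomologie des groupes topologiques et des alg\`ebres de Lie}, Cedic, 1980.
\bibitem{Hr} E. Hrushovski, \emph{Stable group theory and approximate subgroups}, J. Amer. Math. Soc. 25 (2012).
\bibitem{JL} H. Jacquet, R. Langlands, \emph{Automorphic forms on $GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.
\bibitem{Ka} O. Kallenberg, \emph{A counterexample to R. Davidson's conjecture on line processes}, Math. Proc. Cambridge Philos. Soc. 82 (1977).
\bibitem{KMW} W. Kim, J. Marklof, M. Welsh, \emph{Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for 3-tori}, arXiv:2601.03209.
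\bibitem{Maj} P. Major, \emph{Poisson law for the number of lattice points in a random strip with finite area}, Probab. Theory Related Fields 92 (1992).
\bibitem{M1} J. Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms}, Ann. of Math. 158 (2003).
\bibitem{M2} J. Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms II}, Duke Math. J. 115 (2002).
\bibitem{Mar} F. Martin, \emph{Reduced 1-cohomology of connected locally compact groups and applications}, J. Lie Theory 16 (2006).
\bibitem{MZ} D. Montgomery, L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.
\bibitem{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).
\bibitem{Ra} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).
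\bibitem{Sa} P. Sarnak, \emph{Values at integers of binary quadratic forms}, CMS Conf. Proc. 21 (1997).
\bibitem{Sch} S. Schlie, \emph{On the randomized lattice-point count problem}, arXiv:2611.16769.
\bibitem{Si} Ya. Sinai, \emph{Poisson distribution in a geometric problem}, Adv. Soviet Math. 3 (1991).
\bibitem{V} J. VanderKam, \emph{Correlations of eigenvalues on multi-dimensional flat tori}, Comm. Math. Phys. 210 (2000).
\end{thebibliography}
\end{document}
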